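\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Percolation of both colors in the Ising model\\ and crossings in divide and color models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in the nearest neighbor Ising model on $\Z^d$, $d\ge3$, an infinite cluster of plus spins and an infinite cluster of minus spins coexist at every temperature above the critical one, and that this persists in a small external field. For $d\ge5$, we prove the same at and slightly below the critical temperature, so that the minority spins percolate in the ordered phase. The starting point is a crossing estimate which holds for every symmetric divide and color model on $\Z^d$, $d\ge3$, with connected partition elements.

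\medskip\noindent
MSC 2020 \emph{subject classifications.} Primary 60K35; secondary 82B20, 82B43.
\end{abstract}

\section{Introduction, notation and summary of results}\label{s:intro}

Many dependent two-colorings of a graph are obtained by tossing independent coins for the blocks of a random partition. The general framework is due to Steif and Tykesson \cite{ST}.

\begin{definition}
A $\{0,1\}$-valued process $X$ on $\Z^d$ is a \emph{divide and color (DC) model} with parameter $p$ if there is a random partition of $\Z^d$ such that, given the partition, $X$ is constant on each partition element, and these constants are independent and equal to $1$ with probability $p$. We call the model \emph{connected} if the partition can be chosen so that all its elements are connected.
\end{definition}

Throughout, adjacency, paths and connectedness refer to the nearest neighbor graph. Examples of connected DC models are H\"aggstr\"om's model \cite{H}, the fuzzy Potts model and the Ising model with free boundary conditions and no field.

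Forsstr\"om and Steif \cite{FS} analyzed the linear map taking the law of the partition to the law of the coloring, partly in order to understand the Ising model as its field tends to zero; see also \cite{F}. Here we study the geometry of the coloring in this same regime. The question, which for DC models goes back to \cite{H} and for the Ising model is much older, is whether the two colors percolate.

Fix an inverse temperature $J>0$. For a finite set $\Lambda\subseteq\Z^d$ and a field $g\in\R^\Lambda$, let $\mu_{\Lambda,g}$ be the probability measure on $\{-1,1\}^\Lambda$ proportional to
\[
\exp\Bigl(J\sum_{\{x,y\}\subseteq\Lambda\colon x\sim y}\sigma_x\sigma_y+\sum_{x\in\Lambda}g_x\sigma_x\Bigr).
\]
We identify $h\in\R$ with the constant field, and let $J_c=J_c(d)$ be the critical value of $J$. For a configuration $\sigma$, we write $\sigma^+$ and $\sigma^-$ for its sets of plus and minus sites. We say that there is \emph{coexistence at $(J,h)$} if, under every Gibbs measure on $\Z^d$ with these parameters, both $\sigma^+$ and $\sigma^-$ almost surely have an infinite component.

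On $\Z^2$ with $h=0$, neither sign percolates when $J<J_c$ \cite{CNPR}. On $\Z^3$, simulations going back to \cite{MK} indicate coexistence at $h=0$ for all $J\le J_c$, and even slightly beyond. Campanino and Russo \cite{CR} proved that the site percolation threshold of $\Z^3$ is less than $1/2$, which gives coexistence when $J$ and $|h|$ are small. Jiang and Lang \cite{JL1} reached all $J<J_c$ on three-dimensional lattices which contain the triangular lattice, where planar self-duality is available. Our first result settles the whole high temperature phase on $\Z^d$.

\begin{theorem}\label{t:high}
Let $d\ge3$ and $0<J<J_c$. Then there is $\delta>0$ such that there is coexistence at $(J,h)$ whenever $|h|<\delta$.
\end{theorem}

Aizenman, Bricmont and Lebowitz \cite{ABL} showed that for sufficiently large $d$, the minority spins percolate also slightly below the critical temperature; see \cite{JL2} for recent work on this problem. We obtain this in every dimension above four.

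\begin{theorem}\label{t:low}
Let $d\ge5$. Then there are $\eta,\delta>0$ such that there is coexistence at $(J,h)$ whenever $J_c\le J\le J_c+\eta$ and $|h|<\delta$. In particular, for $J\in(J_c,J_c+\eta]$, the minus spins percolate in the plus phase.
\end{theorem}

\begin{remark}
The conclusion of Theorem~\ref{t:low} is expected to hold also for $d=3,4$. We do not prove this, and Remark~\ref{r:34} shows where our argument stops. For analogous results on the Gaussian free field and on smooth Gaussian fields, see \cite{BLM,DPR} and \cite{DRRV}.
\end{remark}

Both theorems rest on a substitute for planar self-duality, whose simplest consequence concerns general DC models. Let $|x|$ be the supremum norm and $B_n\coloneqq\{x\in\Z^d\colon|x|\le n\}$. Let $\D_n$ be the collection of subsets of $\Z^d$ which contain a path in $B_{3n}$ whose endpoints $x,y$ satisfy $|x-y|\ge n$.

\begin{theorem}\label{t:DC}
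Let $d\ge3$ and let $X$ be a connected DC model on $\Z^d$ with $p=1/2$. Then for all $n\ge2$,
\[
\Pb\bigl(\{x\colon X_x=1\}\in\D_n\bigr)\ge1/3.
\]
\end{theorem}

\begin{remark}
No invariance, mixing or positive association is assumed here. The statement is false for $d=2$, already for the i.i.d.\ process. Connectedness cannot be dropped either, since the partition into even and odd sites gives probability $1/4$.
\end{remark}

We now describe the proofs. If the plus spins do not reach far from a box, then the box is surrounded by a wall of minus spins. This wall need not contain any edge, as a diagonal plane shows. However, we prove that for every two-coloring of the sites just outside the wall, one of the two colors forms a long path together with the wall. Given the wall, these sites dominate a symmetric coloring, so a long minus path exists with probability at least $1/2$. Conditioning on such a wall is a classical idea; see \cite{CNPR,BLM}.

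In the Ising model, the wall also attracts its neighbors. The estimate therefore survives when a small fraction of all sites is deleted independently. We then show that reversing a small field costs less than such a deletion. This gives long plus paths in a strictly negative field, and a sharpness argument turns these into an infinite cluster.

The topological lemma and Theorem~\ref{t:DC} are proved in Section~\ref{s:hex}. Section~\ref{s:noise} compares external fields with independent deletions, and Section~\ref{s:main} contains the proofs of Theorems~\ref{t:high} and~\ref{t:low}.

\section{Crossings along a wall}\label{s:hex}

\subsection{A Hex lemma for the cubic lattice}

Let $Q\subseteq\Z^3$ be a product of three finite intervals, each with at least two points. Its \emph{lower} and \emph{upper $i$-faces} are the sets where the $i$th coordinate is minimal and maximal. Suppose that $Q$ is partitioned into sets $A$, $W$ and $U$ such that
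\begin{enumerate}[(a)]
\item no point of $A$ is adjacent to a point of $U$;
\item the lower $3$-face is disjoint from $U$, and the upper $3$-face is contained in $U$.
\end{enumerate}
Let $S$ be the set of points of $U$ which are adjacent to $W$. For $R\subseteq S$, put
\[
\widehat R\coloneqq R\cup\{w\in W\colon|w-u|\le1\text{ for some }u\in R\}.
\]
We say that $R$ is \emph{crossing} if, for $i=1$ or $i=2$, the set $\widehat R$ contains a path between the two $i$-faces of $Q$. This property is increasing in $R$.

\begin{lemma}\label{l:hex}
If $S$ is the disjoint union of $S_1$ and $S_2$, then $S_1$ or $S_2$ is crossing.
\end{lemma}

\begin{proof}
A \emph{cell} is the vertex set of a face, of dimension $0$, $1$, $2$ or $3$, of a unit cube in $Q$. A cell is \emph{mixed} if it meets both $U$ and $Q\setminus U$. For a mixed cell $F$, let $T(F)\subseteq S$ be the set of points of $U\cap F$ adjacent to $W\cap F$. This set is nonempty by (a). Put $T_i(F)\coloneqq T(F)\cap S_i$. We call the color $i\in\{1,2\}$ \emph{good} for $F$ if $T_i(F)$ is nonempty and lies in a single component of $T_i(F)\cup(W\cap F)$.

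\begin{step}\label{st:local}
Every mixed cell has a good color.
\end{step}

Suppose first that $F$ contains a point $a\in A$. By (a), every point of $U\cap F$ has graph distance $2$ or $3$ from $a$. Two such points at distance $2$ from $a$ have a common neighbor in $F$ adjacent to $a$, and by (a) this neighbor is in $W$. A point of $F$ at distance $3$ from $a$ is adjacent to all those at distance $2$. Hence every color present in $T(F)$ is good.

Suppose next that $F\subseteq W\cup U$. We consider the number of components of $W\cap F$.

\emph{One component.} Every color present in $T(F)$ is good.

\emph{Two components.} If some point of $F$ is adjacent to both, then it belongs to $T(F)$ and its color is good. Otherwise $F$ is a cube and $W\cap F$ consists of two antipodal points $w,w'$. Then $T(F)$ is a hexagon, each edge of which joins a neighbor of $w$ to a neighbor of $w'$. If one of these edges is monochromatic, its color is good. If none is, the two color classes are the neighborhoods of $w$ and of $w'$ in $F$, and both colors are good.

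\emph{At least three components.} Now $F$ is a cube. Points in different components are not adjacent. They are not antipodal either, since every other point of $F$ would then be adjacent to one of them. Hence they are at distance $2$. It follows that $W\cap F$ consists of three or four points of the same parity, and that the points of $T(F)$ have the other parity. Any two points of $T(F)$ have two common neighbors in $F$, at least one of which is in $W$. So every color present in $T(F)$ is good.

\begin{step}\label{st:global}
If the cells are colored with $1$, $2$ and $3$, then for some $i$ there are cells $F_0,\dots,F_k$ of color $i$ such that $F_0$ lies in the lower $i$-face, $F_k$ lies in the upper $i$-face, and of any two consecutive cells one contains the other.
\end{step}

This is a form of the three-dimensional Hex theorem of Gale \cite{G}, and we include the argument. Consider the barycentric subdivision of the solid box. Its vertices are the centers of the cells, and its simplices correspond to chains of cells under inclusion.

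Suppose that the claim fails. At the center of a cell of color $i$, let $f\coloneqq-e_i$ if the cell is joined to the lower $i$-face by a sequence as above, and $f\coloneqq e_i$ otherwise. Extend $f$ affinely to each simplex. The $i$th coordinate of $f$ is nonpositive on the lower $i$-face and nonnegative on the upper one. By the Poincar\'e--Miranda theorem, $f$ has a zero. A simplex containing this zero has two vertices with values $e_i$ and $-e_i$ for some $i$. The corresponding cells both have color $i$ and one contains the other, which contradicts the definition of $f$.

\medskip
To finish the proof, give each mixed cell a good color and all other cells color $3$, and apply Step~\ref{st:global}. Along a sequence of color $3$, either all cells are contained in $U$ or all are disjoint from $U$. By (b), we therefore have $i\in\{1,2\}$. If $F\subseteq F'$ are mixed, then $T_i(F)\subseteq T_i(F')$. Moreover, $W\cap F_j\subseteq\widehat{S_i}$ since $T_i(F_j)\ne\emptyset$. As $i$ is good for each $F_j$, the nonempty sets $T_i(F_0),\dots,T_i(F_k)$ all lie in one component of $\widehat{S_i}$.
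\end{proof}

\subsection{Connected divide and color models}\label{ss:wall}

Fix $d\ge3$ and $n\ge2$. We identify $\Z^3$ with $\Z^3\times\{0\}^{d-3}$, and let
\[
Q_n\coloneqq\bigl([-n,n]^2\times[0,3n]\bigr)\cap\Z^3\subseteq B_{3n}.
\]
Given $V\subseteq\Z^d$, let $A=A(V)$ be the component of $B_n\cup V$ containing $B_n$. Let $W=\partial A$ be the set of points outside $A$ which are adjacent to $A$, and let $U\coloneqq\Z^d\setminus(A\cup W)$. We will use three observations.
\begin{enumerate}[(W1)]
\item $W$ is disjoint from $V$. For a fixed set $A_0$, whether $A(V)=A_0$ depends only on $V\cap(A_0\cup\partial A_0)$.
\item If $V\notin\D_n$, then $A\subseteq B_{2n}$. Indeed, otherwise $V$ contains a path in $B_{2n+1}$ from a point of norm $n+1$ to a point of norm $2n+1$.
\item If $A\subseteq B_{2n}$, then the intersections of $A$, $W$ and $U$ with $Q_n$ satisfy (a) and (b). Defining $S$ and $\widehat R$ from these intersections, we have $\widehat R\in\D_n$ for every crossing set $R\subseteq S$.
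\end{enumerate}
Call a random subset $R$ of $S$ \emph{symmetric} if it has the same law as $S\setminus R$. By Lemma~\ref{l:hex},
\begin{equation}\label{e:half}
\Pb(R\text{ is crossing})\ge1/2\quad\text{if $R$ stochastically dominates a symmetric set.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:DC}]
By conditioning, we may assume that the partition is deterministic. Let $V\coloneqq\{x\colon X_x=1\}$ and $q\coloneqq\Pb(V\in\D_n)$. Condition on $A(V)=A$, where $A\subseteq B_{2n}$. By (W1), the partition elements disjoint from $A\cup W$ still have independent fair colors. Any other element which meets $S$ must meet $W$, since it is connected, and so it has color $0$.

Giving the latter elements fresh fair colors can only shrink $S\setminus V$, and it makes this set symmetric. By \eqref{e:half}, $S\setminus V$ is crossing with conditional probability at least $1/2$. In that case $\Z^d\setminus V\in\D_n$, by (W1) and (W3). Since $V$ and its complement have the same law, (W2) gives $q\ge(1-q)/2$.
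\end{proof}

\section{External fields and independent deletions}\label{s:noise}

An \emph{$\varepsilon$-random subset} of a set contains each of its points independently with probability $\varepsilon$. In this section, we show that a fixed field outweighs the deletion of a sufficiently sparse random subset, and that the deletion of a fixed $\varepsilon$-random subset outweighs a sufficiently small field.

\subsection{Facts about the Ising model}

We write $\av{\cdot}_{\Lambda,g}$ for expectation under $\mu_{\Lambda,g}$ and $\av{\sigma_x;\sigma_y}_{\Lambda,g}$ for the covariance. The first three facts are classical; see \cite{FV}.
\begin{enumerate}[(F1)]
\item (FKG) Given the spins on any set, the conditional law of the other spins is stochastically increasing in the given values and in $g$.
\item (Griffiths and GHS) For $g\ge0$, both $\av{\sigma_x}_{\Lambda,g}$ and $\av{\sigma_x\sigma_y}_{\Lambda,g}$ are increasing in $\Lambda$ and $g$, and $\partial^2\av{\sigma_x}_{\Lambda,g}/\partial g_y\partial g_z\le0$.
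\item For $h\ne0$ there is a unique Gibbs measure $\mu_h$. It is translation invariant and ergodic, and it is the limit of $\mu_{B_N,h}$. It is stochastically dominated by every Gibbs measure with a larger field.
\item (Ding, Song and Sun \cite[Theorem 1.1]{DSS}) For all $g\in\R^\Lambda$, $k\in[0,\infty)^\Lambda$ and $x\in\Lambda$,
\[
\av{\sigma_x}_{\Lambda,g+k}-\av{\sigma_x}_{\Lambda,g-k}\le2\av{\sigma_x}_{\Lambda,k}.
\]
\end{enumerate}
For $h>0$, define
\[
m(J,h)\coloneqq\av{\sigma_0}_h,\qquad C_h(y)\coloneqq\av{\sigma_0;\sigma_y}_h\ge0,\qquad\chi_3(J,h)\coloneqq\sum_{y\in\Z^3}C_h(y).
\]
Note that the last sum is over the three-dimensional subspace only. By (F2), $\av{\sigma_0}_{\Lambda,h}$ is concave in $h\ge0$, so its derivative is at most $1/h$. Fatou's lemma then gives
\begin{equation}\label{e:chi}
\sum_{y\in\Z^d}C_h(y)\le1/h.
\end{equation}
We also need the following.
\begin{enumerate}[(F1)]\setcounter{enumi}{4}
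\item (Aizenman, Barsky and Fern\'andez \cite{ABF}) If $J<J_c$, then the zero field susceptibility $\chi\coloneqq\sum_{y\in\Z^d}\av{\sigma_0\sigma_y}_0$ is finite.
\item (Aizenman and Fern\'andez \cite{AF}) If $d\ge5$, there is $K_1=K_1(d)$ such that $m(J_c,h)\le K_1h^{1/3}$ for all $h>0$.
\item (Infrared bound \cite{FSS}) There is $K_2=K_2(d)$ such that the Fourier transform of $C_h$ satisfies $\widehat C_h(\xi)\le K_2/(J|\xi|^2)$ for all $h>0$ and all nonzero $\xi\in[-\pi,\pi]^d$. (The bound in \cite{FSS} allows an arbitrary single-spin distribution, and hence a field.)
\end{enumerate}

\subsection{A fixed field outweighs a sparse deletion}

Let $\kappa\coloneqq(1+e^{4dJ})^{-1}$ and $\gamma(J)\coloneqq\kappa(1-\kappa)(1-e^{-2J})$.

\begin{lemma}\label{l:bias}
Let $S\subseteq\Lambda$, and let $g\le0$ on $\Lambda$ with $g\le-J$ on $S$. Let $Y\sim\mu_{\Lambda,g}$, and let $Z$ be an independent $\varepsilon$-random subset of $S$, where $\varepsilon\le\gamma(J)$. Then $(Y^-\cap S)\setminus Z$ stochastically dominates a symmetric subset of $S$.
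\end{lemma}

\begin{proof}
Let $\tau\sim\mu_{\Lambda,0}$, so that $\tau^-\cap S$ is symmetric. We reveal $R\coloneqq(Y^-\cap S)\setminus Z$ one site at a time. Let $x$ be the next site and $S'$ the set of earlier sites, and suppose that $R\cap S'=R'$. Put
\[
a\coloneqq\Pb(\tau_x=-1\mid\tau^-\cap S'=R')\in[\kappa,1-\kappa].
\]
Given $R\cap S'=R'$, the law of $Y$ is a mixture of its laws given $Y^-\cap S'=R''$, over sets $R''\supseteq R'$. By (F1), the probability that $Y_x=-1$ can only decrease if we replace $R''$ by $R'$ and $g$ by $-J\mathbf 1_{\{x\}}$. This probability is therefore at least
\[
\frac{a}{a+(1-a)e^{-2J}}\ge a+a(1-a)(1-e^{-2J})\ge a+\varepsilon.
\]
Hence $\Pb(x\in R\mid R\cap S'=R')\ge a$. Since $a$ is increasing in $R'$ by (F1), we can couple site by site so that $R\supseteq\tau^-\cap S$.
\end{proof}

\subsection{A fixed deletion outweighs a small field}

For $\delta>0$ and $v\ge0$, let
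\[
\Psi_{J,\delta}(v)\coloneqq2\inf_{h\ge\delta}\bigl(m(J,h)+v\chi_3(J,h)\bigr).
\]
Given $T>0$, we call $(J,\delta)$ \emph{$T$-admissible} if $\delta\in(0,1]$ and there is a continuously differentiable function $w\colon[0,T]\to(0,1]$ with $w'\ge\Psi_{J,\delta}(w)$. The next lemma is the only place where the restrictions $J<J_c$ and $d\ge5$ are used.

\begin{lemma}\label{l:adm}
Let $T>0$.
\begin{enumerate}[(i)]
\item If $J<J_c$, then $(J,\delta)$ is $T$-admissible for some $\delta$.
\item If $d\ge5$, there are $\eta\in(0,1]$ and $\delta$ such that $(J,\delta)$ is $T$-admissible for all $J\in[J_c,J_c+\eta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). By (F2), $m(J,\delta)\le\chi\delta$ and $\chi_3(J,\delta)\le\chi$, and $\chi$ is finite by (F5). Thus $\Psi_{J,\delta}(v)\le2\chi(\delta+v)$. We can take $\delta\coloneqq e^{-4\chi T}$ and $w(t)\coloneqq\delta e^{4\chi t}$.

(ii). Let $J\ge J_c$ and $h\le1/8$. By \eqref{e:chi}, (F7) and the fact that $d-3\ge2$,
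\begin{align*}
\chi_3(J,h)&=\int_{[-\pi,\pi]^{d-3}}\widehat C_h(0,0,0,\xi)\,\frac{d\xi}{(2\pi)^{d-3}}\\
&\le\int_{[-\pi,\pi]^{d-3}}\min\Bigl(\frac1h,\frac{K_2}{J_c|\xi|^2}\Bigr)\frac{d\xi}{(2\pi)^{d-3}}\le K_3\log(1/h),
\end{align*}
where $K_3$ depends only on $d$. Let
\[
K\coloneqq\frac{4K_1}{\log2}+6K_3,\qquad v_0\coloneqq2^{-e^{KT}},\qquad\delta\coloneqq v_0^3.
\]
The function $m$ is upper semicontinuous in $(J,h)$, being the infimum of the finite volume magnetizations with plus boundary conditions. Hence the set of $(J,v)$ with $m(J,v^3)<2K_1v$ is open. By (F6) it contains $\{J_c\}\times[v_0,1/2]$, and so it contains $[J_c,J_c+\eta]\times[v_0,1/2]$ for some $\eta\in(0,1]$. For such $(J,v)$, the choice $h=v^3$ gives
\[
\Psi_{J,\delta}(v)\le Kv\log(1/v).
\]
The function $w(t)\coloneqq v_0^{\exp(-Kt)}$ increases from $v_0$ to $1/2$ on $[0,T]$ and satisfies $w'=Kw\log(1/w)$, as required.
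\end{proof}

\begin{remark}\label{r:34}
What matters in (ii) is that $\int_0dv/(v\log(1/v))$ diverges. For $d=3,4$, the same computation bounds $\chi_3(J_c,h)$ only by a power of $1/h$, which is not enough.
\end{remark}

The proof of the next lemma uses Eldan's stochastic localization \cite{E}, in the form described in \cite{EM}. The same stochastic differential equation was used for the Ising model on trees in \cite{NSZ}. The idea of controlling a flow of this kind uniformly in the field by means of (F4) is due to Bauerschmidt and Dagallier \cite{BD}.

\begin{lemma}\label{l:dom}
Let $(J,\delta)$ be $T$-admissible, let $\mathcal N$ be a standard normal variable, and suppose that
\begin{equation}\label{e:eps}
\Pb\bigl(\sqrt T\mathcal N>T/2-1\bigr)+e^{4dJ+2-T}\le\varepsilon\le1.
\end{equation}
Let $\Lambda$ be finite and $Q\subseteq\Lambda\cap\Z^3$. Let $X\sim\mu_{\Lambda,\delta}$ and $Y\sim\mu_{\Lambda,-\delta}$, and let $Z$ be an $\varepsilon$-random subset of $Q$ independent of $Y$. Then $X^-\cap Q$ stochastically dominates $(Y^-\cap Q)\setminus Z$.
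\end{lemma}

\begin{proof}
We regard vectors in $\R^Q$ as fields which vanish outside $Q$.

We first recall the construction. Let $\sigma\sim\mu_{\Lambda,h}$, let $b$ be an independent standard Brownian motion in $\R^Q$, and put $G_t\coloneqq t\sigma|_Q+b_t$. Since $\sigma_x^2=1$, Bayes' formula shows that the law of $\sigma$ given $(G_s)_{s\le t}$ is $\mu_{\Lambda,h+G_t}$. By L\'evy's characterization,
\begin{equation}\label{e:sde}
G_t(x)=\int_0^t\av{\sigma_x}_{\Lambda,h+G_s}\,ds+\tilde b_t(x),\qquad x\in Q,
\end{equation}
for a standard Brownian motion $\tilde b$. The drift is bounded and Lipschitz, so \eqref{e:sde} has a unique strong solution. Consequently, if we solve \eqref{e:sde} and then sample $\sigma$ from $\mu_{\Lambda,h+G_T}$, then $\sigma$ has law $\mu_{\Lambda,h}$, and $G_T-T\sigma|_Q$ is an i.i.d.\ $N(0,T)$ vector independent of $\sigma$.

Let $G$ and $H$ solve \eqref{e:sde} with the same $\tilde b$, for $h=\delta$ and $h=-\delta$ respectively. Let $w$ be as in the definition of admissibility. We claim that
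\begin{equation}\label{e:close}
G_t(x)-H_t(x)<w(t)\le1\qquad\text{for all }x\in Q\text{ and }t\le T.
\end{equation}
For $x\in Q$, $v\ge0$, $h\ge\delta$ and $B_N\supseteq\Lambda$, (F2) gives
\[
\av{\sigma_x}_{\Lambda,\delta+v\mathbf1_Q}\le\av{\sigma_x}_{B_N,h+v\mathbf1_Q}\le\av{\sigma_x}_{B_N,h}+v\sum_{y\in Q}\av{\sigma_x;\sigma_y}_{B_N,h}.
\]
Letting $N\to\infty$ and optimizing over $h$, we get $2\av{\sigma_x}_{\Lambda,\delta+v\mathbf1_Q}\le\Psi_{J,\delta}(v)$. The difference $G-H$ is continuously differentiable. At any time $s$ for which $G_s-H_s\le w(s)$ on $Q$, (F1) and (F4) give
\begin{align*}
\frac{d}{ds}\bigl(G_s(x)-H_s(x)\bigr)&\le\av{\sigma_x}_{\Lambda,\,\delta+H_s+w(s)\mathbf1_Q}-\av{\sigma_x}_{\Lambda,\,-\delta+H_s}\\
&\le2\av{\sigma_x}_{\Lambda,\,\delta+\frac12w(s)\mathbf1_Q}\le\Psi_{J,\delta}(w(s))\le w'(s).
\end{align*}
If $t$ were the first time at which \eqref{e:close} fails, integration would give $G_t-H_t\le w(t)-w(0)<w(t)$ on $Q$, a contradiction. This proves \eqref{e:close}.

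Given $(G,H)$, sample $Y$ from $\mu_{\Lambda,-\delta+H_T}$. Then $Y\sim\mu_{\Lambda,-\delta}$, and
\[
Z_1\coloneqq\{x\in Q\colon H_T(x)-TY_x>T/2-1\}
\]
is an i.i.d.\ set independent of $Y$, whose density is the first term in \eqref{e:eps}. Next sample $X$ from $\mu_{\Lambda,\delta+G_T}$, one spin at a time, using fresh independent uniform variables $(u_x)_{x\in\Lambda}$. We let $X_x=1$ exactly when $u_x$ is at most the conditional probability of this value. Then $X\sim\mu_{\Lambda,\delta}$. Put
\[
Z_2\coloneqq\{x\in Q\colon u_x\le e^{4dJ+2-T}\}.
\]
If $x\in(Y^-\cap Q)\setminus Z_1$, then $G_T(x)\le-T/2$ by \eqref{e:close}. Whatever the other spins of $X$ are, the conditional probability that $X_x=1$ is then at most $e^{2(2dJ+\delta-T/2)}\le e^{4dJ+2-T}$. Hence
\[
X^-\cap Q\supseteq(Y^-\cap Q)\setminus(Z_1\cup Z_2).
\]
Since $Z_1\cup Z_2$ is an i.i.d.\ set of density at most $\varepsilon$ which is independent of $Y$, the lemma follows.
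\end{proof}

\section{Percolation of both colors}\label{s:main}

\begin{proof}[Proof of Theorems~\ref{t:high} and~\ref{t:low}]
\setcounter{step}{0}
We first choose the constants. Let $I\coloneqq\{J\}$ for Theorem~\ref{t:high} and $I\coloneqq[J_c,J_c+1]$ for Theorem~\ref{t:low}, and let $\gamma_0\coloneqq\min_I\gamma>0$.

Given $Z\subseteq\Z^3$, call $u\in\Z^3$ \emph{clean} if there is no $z\in Z$ with $|z-u|\le1$. If $Z$ is an $\varepsilon$-random subset of $\Z^3$, the clean sites form a $2$-dependent field of density at least $1-27\varepsilon$. By the theorem of Liggett, Schonmann and Stacey \cite{LSS}, we can fix $\varepsilon>0$ so small that they stochastically dominate a $(1-\gamma_0)$-random set. Next, fix $T$ so large that \eqref{e:eps} holds throughout $I$. Finally, take $\delta$ (and $\eta$) from Lemma~\ref{l:adm}. From now on, $J\in I$ is such that $(J,\delta)$ is $T$-admissible.

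\begin{step}\label{st:cross}
For all $n\ge2$, we have $\mu_{-\delta}(\sigma^+\in\D_n)\ge1/3$.
\end{step}

\begin{proof}[Proof of Step~\ref{st:cross}]
Let $\Lambda\coloneqq B_N$ with $N\ge3n$, let $Y\sim\mu_{\Lambda,-\delta}$, and put $q\coloneqq\Pb(Y^+\in\D_n)$. Let $Z$ be an independent $\varepsilon$-random subset of $\Z^3$. We use the notation of Subsection~\ref{ss:wall} with $V=Y^+$.

Condition on $A(Y^+)=A$, where $A\subseteq B_{2n}$. By (W1), this event depends only on the spins in $A\cup W$, and it forces $Y=-1$ on $W$. No point of $U$ is adjacent to $A$. Hence the conditional law of $Y$ on $U\cap\Lambda$ is $\mu_{U\cap\Lambda,g}$, where
\[
g_x=-\delta-J\cdot\#\{w\in W\colon w\sim x\}.
\]
In particular, $g\le0$ everywhere and $g\le-J$ on $S$.

Let $R$ be the set of clean points of $Y^-\cap S$. By the choice of $\varepsilon$ and Lemma~\ref{l:bias}, $R$ stochastically dominates a symmetric subset of $S$. By \eqref{e:half}, it is crossing with conditional probability at least $1/2$. Every point of $\widehat R$ has spin $-1$ and is within distance $1$ of a clean point, so $\widehat R\subseteq(Y^-\cap Q_n)\setminus Z$. Using (W2) and (W3), we obtain
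\[
\Pb\bigl((Y^-\cap Q_n)\setminus Z\in\D_n\bigr)\ge\frac{1-q}{2}.
\]
By Lemma~\ref{l:dom}, the left hand side is at most $\mu_{\Lambda,\delta}(\sigma^-\in\D_n)$, which equals $q$ by spin flip symmetry. Thus $q\ge1/3$. Since the event depends only on the spins in $B_{3n}$, we can let $N\to\infty$.
\end{proof}

\begin{step}\label{st:sharp}
For $h\in(-\delta,0)$, the set $\sigma^+$ has an infinite component $\mu_h$-almost surely.
\end{step}

\begin{proof}[Proof of Step~\ref{st:sharp}]
We follow the method of Duminil-Copin, Raoufi and Tassion \cite{DRT}. Let $E_n$ be the event that a path of plus spins joins $0$ to a point of norm $n$. Let $\theta_n(h)$ be its probability for the Ising model on $B_{2n}$ with field $h$ and plus boundary conditions. Put $\theta_0\coloneqq1$ and $\Sigma_n\coloneqq\sum_{j=0}^{n-1}\theta_j$. By (F1), $\theta_n(h)$ is increasing in $h$ and decreasing in $n$. By Step~\ref{st:cross}, translation invariance and a union bound,
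\begin{equation}\label{e:poly}
\theta_n(h)\ge\mu_{-\delta}(E_n)\ge\tfrac13(6n+1)^{-d},\qquad h\ge-\delta,\ n\ge2.
\end{equation}

By (F1), the measure defining $\theta_n$ is monotonic in the sense of \cite{DRT}. Theorem~1.1 there states that if a decision tree determines the increasing event $E_n$ and reveals $\sigma_x$ with probability $r_x$, then
\begin{equation}\label{e:osss}
\theta_n(1-\theta_n)\le\sum_xr_x\operatorname{Cov}\bigl(\mathbf1_{E_n},\mathbf1_{\{\sigma_x=1\}}\bigr).
\end{equation}
For $1\le k\le n$, use the tree which reveals all spins at sites of norm $k$ and then explores their plus clusters within $B_n$. It reveals $\sigma_x$ only if $|x|=k$, or if some neighbor $y\in B_n$ of $x$ is joined by a plus path to a point of norm $k$. For a given $y$, the latter event has probability at most $\theta_j$, where $j=\lfloor\frac12\bigl|k-|y|\bigr|\rfloor$. This follows from (F1), since $y+B_{2j}\subseteq B_{2n}$. Each $j$ arises from at most four values of $k$. Hence the sum over $k$ of $r_x$ is at most $1+8d\Sigma_n\le9d\Sigma_n$.

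The derivative of $\theta_n$ in $h$ is $\sum_x\operatorname{Cov}(\mathbf1_{E_n},\sigma_x)$, and all these covariances are nonnegative. For $h\le0$, we have $1-\theta_n\ge\kappa$, since $E_n$ requires $\sigma_0=1$. Summing \eqref{e:osss} over $k$ therefore gives
\[
\theta_n'\ge c\,\frac{n}{\Sigma_n}\,\theta_n\quad\text{on }[-\delta,0],\qquad c\coloneqq\frac{2\kappa}{9d}.
\]
By \cite[Lemma 3.1]{DRT}, applied to $\theta_n/c$, these inequalities imply that there is $h_1\in[-\delta,0]$ such that $\theta_n(h)$ decays exponentially in $n$ for $h\in[-\delta,h_1)$, while $\lim_n\theta_n(h)>0$ for $h\in(h_1,0]$. By \eqref{e:poly}, $h_1=-\delta$.

Now fix $h\in(-\delta,0)$. Since $E_n\subseteq E_k$ for $n\ge k$ and the Gibbs measure is unique, we have $\mu_h(E_k)\ge\lim_n\theta_n(h)>0$ for every $k$. So the origin lies in an infinite plus cluster with positive probability, and ergodicity gives the claim.
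\end{proof}

Finally, let $|h|<\delta$ and let $\mu$ be any Gibbs measure at $(J,h)$. Choose $h'$ with $-\delta<h'<\min(h,0)$. By (F3), $\mu$ stochastically dominates $\mu_{h'}$. By Step~\ref{st:sharp}, $\sigma^+$ therefore has an infinite component $\mu$-almost surely. The spin flip of $\mu$ is a Gibbs measure at $(J,-h)$, so the same holds for $\sigma^-$.
\end{proof}

\end{document}
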